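\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Hp}{\mathcal H_{pp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Ran}{\operatorname{Ran}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title[Time-periodic $L^r$ potentials]
{On asymptotic completeness for the Schr\"odinger equation with time-periodic $L^r$ potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study scattering in $\R^n$, $n\ge3$, by time-periodic potentials which satisfy only an integrability condition. We prove asymptotic completeness in the scale invariant classes $L^q_tL^r_x$, $n/2<r\le (n+1)/2$, and show that the upper bound on $r$ is necessary. The proof is based on a uniform resolvent estimate for the Floquet Hamiltonian.
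\end{abstract}

\maketitle

\section{Introduction}

We are concerned with the initial value problem
\begin{equation*}
\left\{
\begin{array}{l}
iu_t+\Delta u=V(t,x)u,\quad (t,x)\in\R\times\R^n,\\
u(0,x)=f(x),
\end{array}\right.
\end{equation*}
where $V$ is real and $2\pi$-periodic in $t$. Let $U(t,s)$ be the propagator and $\mathcal U=U(2\pi,0)$. The closed span $\Hp\subset L^2(\R^n)$ of the eigenvectors of $\mathcal U$ is the space of bound states. \emph{Asymptotic completeness} means that the wave operators exist and reach all the other states:
\begin{equation}\label{ac}
\Omega_\pm=\operatorname*{s-lim}_{t\to\pm\infty}U(0,t)e^{it\Delta},\qquad \Ran\Omega_\pm=\Hp^\perp .
\end{equation}
Every solution is then asymptotically the sum of a bound state and a free wave, and $\mathcal U$ has no singular continuous spectrum.

For time-independent potentials with $|V(x)|\le C(1+|x|)^{-1-\eta}$, $\eta>0$, this is the Agmon--Kato--Kuroda theorem (see \cite{A,RS}). The time-periodic theory goes back to Yajima \cite{Y1} and Howland \cite{H}, and was developed further in \cite{KY,Yo}. Weder \cite{W} allowed local $L^{3/2}$ singularities when $n=3$. See \cite{Sk} for recent work on many-body systems. These results are formulated in terms of the decay of $V$ as $|x|\to\infty$.

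\subsection{Potentials in Lebesgue spaces}
In the time-independent case decay can be replaced by integrability. After the work of Goldberg and Schlag \cite{GS}, Ionescu and Schlag \cite{IS} proved \eqref{ac} for all real $V\in L^r(\R^n)$, $n/2\le r\le(n+1)/2$, $n\ge3$. The exponent $(n+1)/2$ comes from the Stein--Tomas restriction theorem. For time-periodic potentials the closest result is due to Goldberg \cite{G}, who obtained global Strichartz estimates for $V\in L^{n/2}_xL^\infty_t$ under hypotheses on resonances and eigenfunctions. As far as we know, the problem of extending the theorem of Ionescu and Schlag to time-periodic potentials has remained open for every $r>n/2$.

The purpose of this paper is to solve this problem for $n\ge3$. With $\T=\R/2\pi\Z$, we consider
\begin{equation}\label{class}
V\in L^q_tL^r_x:=L^q(\T;L^r(\R^n)),\qquad \frac1q+\frac n{2r}=1,\qquad r>\frac n2 .
\end{equation}
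These are the scale invariant classes in which the propagator is constructed from Strichartz estimates (\cite{Y2,DPV}). They contain $L^\infty_tL^r_x$. In particular they contain $W(x-X(t))$ for every $W\in L^r$ and every measurable periodic path $X$. Such a potential need not belong to $L^r_xL^\infty_t$, so the order of integration matters.

\subsubsection*{\textbf{Necessary condition}}
Completeness in the class \eqref{class} requires
\begin{equation}\label{nec}
r\le \frac{n+1}2 .
\end{equation}
Indeed, Yafaev \cite{Ya} discovered that an anisotropic potential can open an additional scattering channel. A simple example of this type gives the following (see Section \ref{sec4}).

\begin{prop}\label{counter}
Let $n\ge3$ and $r>(n+1)/2$. There is a real, bounded, smooth, time-independent $V\in L^r(\R^n)$ for which \eqref{ac} fails.
\end{prop}

\subsubsection*{\textbf{Sufficiency part}}
Our main result is that \eqref{nec} is also sufficient. No smallness, regularity or spectral hypothesis is needed.

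\begin{thm}\label{main}
Let $n\ge3$, $n/2<r\le(n+1)/2$, and let $V$ be a real potential satisfying \eqref{class}. Then \eqref{ac} holds. The eigenvalues of $\mathcal U$ other than $1$ have finite multiplicity and can accumulate only at $1$. If $f$ is an eigenvector for such an eigenvalue, then $(1+|x|)^\ell U(t,0)f\in L^2([0,2\pi]\times\R^n)$ for every $\ell$.
\end{thm}

In three dimensions, for example, the theorem applies to every real $V\in L^4_tL^2_x$. It is deduced from an estimate for the free Floquet Hamiltonian
\[K_0=-i\partial_t-\Delta\quad\text{on }L^2(\T\times\R^n),\qquad R_0(z)=(K_0-z)^{-1}.\]
Given $r$, define
\[
\frac1p=\frac n{4r},\qquad \frac1\rho=\frac12-\frac1{2r},\qquad Y=L^p_tL^\rho_x,\qquad Y'=L^{p'}_tL^{\rho'}_x .
\]
Then $(p,\rho)$ is an admissible pair for the Strichartz estimate, and multiplication by $V$ maps $Y$ to $Y'$.

\begin{thm}\label{res}
Let $n\ge3$ and $n/2<r\le(n+1)/2$. For $z\in\mathbb C\setminus\R$,
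\begin{equation}\label{resest}
\|R_0(z)F\|_{Y}\le C\big(1+\dist(z,\Z)^{-1/q}\big)\|F\|_{Y'},
\end{equation}
where $C$ depends only on $n$ and $r$.
\end{thm}

This is a time-periodic version of the inequality of Kenig, Ruiz and Sogge \cite{KRS}, which for the same range of $r$ reads
\begin{equation}\label{krs}
\|(-\Delta-\zeta)^{-1}f\|_{L^\rho(\R^n)}\le C|\zeta|^{-1/q}\|f\|_{L^{\rho'}(\R^n)},\qquad \zeta\in\mathbb C\setminus[0,\infty).
\end{equation}
It also locates the quasi-energies of complex potentials.

\begin{thm}\label{eig}
Let $n,r$ be as above and let $V$ be a complex potential satisfying \eqref{class}. If $(K_0+V)u=zu$ for some nonzero $u\in L^2(\T\times\R^n)\cap Y$, then
\[\dist(z,\Z)\le C\int_0^{2\pi}\|V(t)\|_{L^r}^q\,dt,\]
where $C$ depends only on $n$ and $r$.
\end{thm}

By scaling, Theorem \ref{eig} contains Frank's bound $|z|\le C\|V\|_{L^r}^q$ for time-independent potentials \cite{Fr}.

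Applying \eqref{krs} to each Fourier mode in $t$ gives an estimate in $L^\rho_xL^2_t$, which is suited to potentials in $L^r_xL^\infty_t$. For \eqref{resest} we have to control the interference of the roughly $N^2$ modes which are resonant at spatial frequency $N$. We decompose the Duhamel integral dyadically in time and treat the pieces as multipliers concentrated near the paraboloid, as in Lee and Seo \cite{LS}. We then interpolate a kernel bound with an estimate obtained from the decoupling theorem of Bourgain and Demeter \cite{BD}. Related uses of decoupling appear in \cite{Hi} for the resolvent on the torus and in \cite{Ba} for waveguides. Here the interpolation gains a power which absorbs the loss in decoupling. This gain disappears when $n=2$, and we do not treat that case.

Section \ref{sec2} contains the estimates for the dyadic pieces. The three theorems are proved in Section \ref{sec3}, and Proposition \ref{counter} in Section \ref{sec4}.

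We write $\|\cdot\|_a$ for the norm of $L^a(\T\times\R^n)$ and $\|\cdot\|_{a\to b}$ for the corresponding operator norms. The Fourier transform on $\T\times\R^n$ is $\widehat F(k,\xi)$, $(k,\xi)\in\Z\times\R^n$, and $\chi(D)$ is a Fourier multiplier in $x$. The indicator function of $E$ is $\mathbf 1_E$. The value of $C$ may change from line to line.

\section{Preliminaries}\label{sec2}

Here we estimate the part of $R_0(z)$ which comes from long times and a single dyadic frequency. We use the two exponents
\[p_0=\frac{2(n+2)}n,\qquad \rho_0=\frac{2(n+1)}{n-1}.\]
Under the assumptions of Theorem \ref{res} we have $2<p<p_0<\rho_0\le\rho<\infty$.

For $g\in L^1(\R)$ and $F$ on $\T\times\R^n$, put
\[S[g]F(t)=\int_\R g(\sigma)e^{i\sigma\Delta}F(t-\sigma)\,d\sigma .\]
This operator has the multiplier $\widehat g(k+|\xi|^2)$, where $\widehat g(s)=\int g(\sigma)e^{-i\sigma s}d\sigma$. In particular,
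\begin{equation}\label{duh}
R_0(z)=iS[\mathbf 1_{\{\sigma>0\}}e^{i\sigma z}],\qquad \im z>0 .
\end{equation}
For $\chi\in C_0^\infty(\R^n)$, the convolution kernel of $S[g]\chi(D)$ on $\T\times\R^n$ is
\begin{equation}\label{ker}
\sum_{\sigma\in t+2\pi\Z}g(\sigma)G_\chi(\sigma,x),\qquad
G_\chi(\sigma,x)=(2\pi)^{-n}\int e^{i(x\cdot\xi-\sigma|\xi|^2)}\chi(\xi)\,d\xi .
\end{equation}
If $g$ is supported in $[-1,1]$, the dispersive estimate and the Hardy--Littlewood--Sobolev inequality give
\begin{equation}\label{short}
\|S[g]\|_{Y'\to Y}+\|S[g]\|_{p_0'\to p_0}\le C\sup|g| .
\end{equation}
We also need the Stein--Tomas theorem \cite{St}. After rescaling it states that
\begin{equation}\label{st}
\int_{S^{n-1}}|\widehat f(s\theta)|^2s^{n-1}d\theta\le Cs^{\frac{n-1}{n+1}}\|f\|_{L^{\rho_0'}(\R^n)}^2,\qquad s>0 .
\end{equation}

From now on $M,N\ge1$ are dyadic numbers and
\[J=\min(M,N^2).\]
For $\mu\in\R$ let
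\[\Sigma_\mu=\big\{(k,\xi)\in\Z\times\R^n:\ N/2\le|\xi|\le2N,\ |k+|\xi|^2-\mu|\le1/M\big\}.\]

\begin{prop}\label{dec}
If $\widehat u$ is supported in $\Sigma_\mu$, then for every $\eta>0$
\[\|u\|_{p_0}^2\le C_\eta J^\eta(M/J)^{\frac1{n+2}}M^{-1}\|u\|_2^2,\]
uniformly in $\mu$, $M$, $N$.
\end{prop}

It is essential that the loss is a power of $J$, since $N$ may be much larger than any power of $M$.

\begin{proof}
Let $\delta=N/J$, so that $\delta\le N$ and $\delta^2\ge 1/M$. Divide $\R^n$ into cubes $\kappa$ of side $\delta$ and write $u_\kappa=\mathbf 1_\kappa(D)u$. The decoupling theorem \cite[Theorem 1.1]{BD}, after rescaling and modulation, says that
\[\|v\|_{L^{p_0}(\R^{1+n})}^2\le C_\eta(N/\delta)^\eta\sum_\kappa\|v_\kappa\|_{L^{p_0}(\R^{1+n})}^2\]
whenever $\widehat v$ is supported in $\{|\xi|\le 2N,\ |\tau+|\xi|^2-\mu|\le2\delta^2\}$. We apply it to $v=\psi(t/L)u$, where $0\ne\widehat\psi\in C_0^\infty(\R)$, and let $L\to\infty$. This gives
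\[\|u\|_{p_0}^2\le C_\eta J^\eta\sum_\kappa\|u_\kappa\|_{p_0}^2 .\]
By orthogonality it remains to prove
\begin{equation}\label{cap}
\|u_\kappa\|_{p_0}^2\le C\log(2J)\,(M/J)^{\frac1{n+2}}M^{-1}\|u_\kappa\|_2^2 .
\end{equation}

\smallskip
\noindent\textit{The case $M\ge N^2$.}
Here $\delta=1/N$, so $|\xi|^2$ varies by $O(1)$ on $\kappa$. Hence $u_\kappa$ is a sum of $O(1)$ terms $e^{ikt}w(x)$. Each $\widehat w$ is supported in a spherical shell of radius $\sim N$ and thickness $O(1/(MN))$. Integrating \eqref{st} in $s$ and using duality, we get $\|w\|_{L^{\rho_0}}^2\le CM^{-1}N^{-2/(n+1)}\|w\|_{L^2}^2$. By H\"older's inequality,
\[\|w\|_{L^{p_0}}^2\le\|w\|_{L^2}^{\frac2{n+2}}\|w\|_{L^{\rho_0}}^{\frac{2(n+1)}{n+2}}\le CM^{-1}(M/N^2)^{\frac1{n+2}}\|w\|_{L^2}^2,\]
and \eqref{cap} follows.

\smallskip
\noindent\textit{The case $M\le N^2$.}
Here $\delta=N/M$. We may assume that $\kappa$ contains a point $\xi_0$ with $|\xi_0|\ge N/2$. Let $\chi(\xi)=\chi_1((\xi-\xi_0)/\delta)$, where $0\le\chi_1\in C_0^\infty$ equals $1$ on $[-1,1]^n$. Fix $g_1\in C_0^\infty(-1,1)$ with $\widehat g_1\ge\mathbf 1_{[-1,1]}$, and let $g(\sigma)=g_1(\sigma/M)e^{i\mu\sigma}$. The multiplier of $S[g]\chi(D)$ is nonnegative, and it is at least $M$ on the support of $\widehat u_\kappa$. Thus
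\[|\langle u_\kappa,F\rangle|^2\le M^{-1}\|u_\kappa\|_2^2\,\langle S[g]\chi(D)F,F\rangle,\]
and it suffices to show that
\begin{equation}\label{log}
\|S[g]\chi(D)\|_{p_0'\to p_0}\le C\log(2M).
\end{equation}

The dispersive estimate and integration by parts give
\[|G_{\chi_1}(s,y)|\le C(1+|s|)^{-n/2}\Big(1+\frac{|y|}{1+|s|}\Big)^{-2}.\]
We have $|G_\chi(\sigma,x)|=\delta^n|G_{\chi_1}(\delta^2\sigma,\delta(x-2\sigma\xi_0))|$, and $\delta|\sigma|+\delta^{-1}\le2N$ when $|\sigma|\le M$. Therefore
\[|G_\chi(\sigma,x)|\le C|\sigma|^{-n/2}\big(1+|x-2\sigma\xi_0|/N\big)^{-2},\qquad 0<|\sigma|\le M .\]
The points $2\sigma\xi_0$, $\sigma\in t+2\pi\Z$, lie on a line and are more than $N$ apart, so the last factor has a bounded sum over these $\sigma$. For dyadic $1\le L\le M$ let $g^L=g\mathbf 1_{\{L<|\sigma|\le2L\}}$. From \eqref{ker} and Plancherel's theorem we obtain
\[\|S[g^L]\chi(D)\|_{1\to\infty}\le CL^{-n/2},\qquad \|S[g^L]\chi(D)\|_{2\to2}\le CL .\]
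Interpolation gives $\|S[g^L]\chi(D)\|_{p_0'\to p_0}\le C$. Summing in $L$ and using \eqref{short} for $|\sigma|\le1$, we get \eqref{log}.
\end{proof}

Fix $0\le\phi\in C_0^\infty(1/2,2)$ with $\sum_{j\in\Z}\phi(2^{-j}s)=1$ for $s>0$. For $z=\lambda+i\varepsilon$, $\varepsilon>0$, define
\[P_N=\phi(|D|/N),\qquad g_M(\sigma)=\phi(\sigma/M)e^{i\sigma z},\qquad T_{M,N}=S[g_M]P_N .\]
The functions $\phi(\sigma)e^{-M\varepsilon\sigma}$ form a bounded set in $C_0^\infty$, so
\begin{equation}\label{mult}
|\widehat g_M(s)|\le CM(1+M|s-\lambda|)^{-2}.
\end{equation}
In the rest of this section the constants are independent of $z$, $M$ and $N$.

\begin{prop}\label{piece}
Let $n\ge3$ and $\gamma=\frac{n-2}{2n(n+1)}$. Then
\begin{align}
\|T_{M,N}\|_{1\to\infty}&\le CJ^{\frac12}M^{-\frac{n-1}2},\label{inf}\\
\|T_{M,N}\|_{\rho_0'\to\rho_0}&\le CJ^{-\gamma},\label{gain}\\
\|T_{M,N}\|_{\rho_0'\to2}+\|T_{M,N}\|_{2\to\rho_0}&\le CNM^{\frac12}.\label{crude}
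\end{align}
\end{prop}

\begin{proof}
For $j=1,2$, the function $h\mapsto\sum_k|\widehat g_M(k+h)|^j$ has period $1$, and its mean is $O(M^{j-1})$ by \eqref{mult}. Substituting $h=s^2$ gives
\begin{equation}\label{mean}
\int_{N/2}^{2N}\sum_{k\in\Z}|\widehat g_M(k+s^2)|^j\,ds\le CNM^{j-1}.
\end{equation}

The kernel \eqref{ker} of $T_{M,N}$ has $O(M)$ terms of size $O(M^{-n/2})$. This proves \eqref{inf} when $M\le N^2$. For $M\ge N^2$ we argue as in \cite[Proposition 2.1]{LS}. If $|x|\le MN/4$, then $|x-2\sigma\xi|\ge MN/4$ on the supports. So each term is $O(N^n(MN^2)^{-\ell})$ for every $\ell$, which is more than we need. If $|x|\ge MN/4$, we write the kernel as a constant times
\[\sum_ke^{ikt}\int\widehat g_M(k+s^2)\phi(s/N)s^{n-1}\int_{S^{n-1}}e^{isx\cdot\theta}d\theta\,ds .\]
The inner integral is $O((MN^2)^{-(n-1)/2})$. By \eqref{mean} the kernel is $O(NM^{-(n-1)/2})$, and \eqref{inf} is proved.

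Next, by \eqref{mult},
\[|\langle T_{M,N}F,G\rangle|\le CM\sum_{l\in\Z}(1+|l|)^{-2}\|\widehat F\|_{L^2(\Sigma_{\lambda+l/M})}\|\widehat G\|_{L^2(\Sigma_{\lambda+l/M})}.\]
Hence the dual form of Proposition \ref{dec} yields
\[\|T_{M,N}\|_{p_0'\to p_0}\le C_\eta J^\eta(M/J)^{\frac1{n+2}}.\]
We have $1/\rho_0=(1-\vartheta)/p_0$ with $\vartheta=\frac2{n(n+1)}$. Interpolation with \eqref{inf} therefore gives
\[\|T_{M,N}\|_{\rho_0'\to\rho_0}\le C_\eta J^\eta(M/J)^{\frac{n-1}{n(n+1)}}J^{\frac1{n(n+1)}}M^{-\frac{n-1}{n(n+1)}}=C_\eta J^{\eta-2\gamma}.\]
Taking $\eta=\gamma$ proves \eqref{gain}.

Finally, every Fourier coefficient of $F$ in $t$ has $L^{\rho_0'}(\R^n)$ norm at most $C\|F\|_{\rho_0'}$. So Plancherel's theorem, \eqref{st} and \eqref{mean} give $\|T_{M,N}F\|_2^2\le CN^2M\|F\|_{\rho_0'}^2$. The same argument applies to the adjoint, and \eqref{crude} follows.
\end{proof}

The bound \eqref{gain} does not decay in $M$ once $M\ge N^2$. To sum these terms we use the following lemma of Bourgain \cite{Bo}, in the form given in \cite[Lemma 2.2]{LS}.

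\begin{lem}\label{sum}
Let $\eta_1,\eta_2>0$ and $1\le b_1,b_2<\infty$. If $\|f_j\|_{b_1}\le A2^{\eta_1j}$ and $\|f_j\|_{b_2}\le A2^{-\eta_2j}$ for all $j$, then
\[\Big\|\sum_jf_j\Big\|_{L^{b,\infty}}\le CA,\qquad \frac1b=\frac{\eta_2/b_1+\eta_1/b_2}{\eta_1+\eta_2}.\]
\end{lem}

\begin{prop}\label{far}
Let $n\ge3$ and $\rho_0\le\rho<\infty$. Then $\big\|\sum_{M\ge1}T_{M,N}\big\|_{\rho'\to\rho}\le C$.
\end{prop}

\begin{proof}
The right side of \eqref{inf} is at most $CM^{1-n/2}$. If $\rho>\rho_0$, interpolation with \eqref{gain} gives a negative power of $M$, and we can sum. Let $\rho=\rho_0$. The terms with $M\le N^2$ are summable by \eqref{gain}, so we consider $M>N^2$.

Put $\beta(a,b)=1-\frac{n+1}2(\frac1a-\frac1b)$. By \eqref{mult}, \eqref{inf} and \eqref{crude},
\begin{equation}\label{quad}
\|T_{M,N}\|_{a\to b}\le CNM^{\beta(a,b)}
\end{equation}
when $(1/a,1/b)$ is one of the points $(\frac12,\frac12)$, $(\frac1{\rho_0'},\frac12)$, $(1,0)$, $(\frac12,\frac1{\rho_0})$. Hence \eqref{quad} holds in their convex hull. The point $Q=(\frac1{\rho_0'},\frac1{\rho_0})$ lies in the interior of this hull. At $Q$ we have $\beta=0$, and \eqref{gain} gives the bound $CN^{-2\gamma}$. We interpolate this bound with \eqref{quad}, giving \eqref{quad} the weight $2\gamma/(1+2\gamma)$. The powers of $N$ cancel, and we find
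\[\|T_{M,N}\|_{a\to b}\le CM^{\beta(a,b)}\]
for all $(1/a,1/b)$ in a fixed open neighborhood of $Q$.

Take a point of this neighborhood with $\beta(a,b)=0$, and choose $b_1,b_2$ close to $b$ with $\beta(a,b_1)>0>\beta(a,b_2)$. By Lemma \ref{sum}, the operator $\sum_{M>N^2}T_{M,N}$ maps $L^a$ to $L^{b,\infty}$, uniformly in $N$ and $z$. The Marcinkiewicz theorem, applied to two such points on opposite sides of $Q$, gives the strong estimate at $Q$.
\end{proof}

\section{Sufficiency part: Proofs of Theorems \ref{main}, \ref{res} and \ref{eig}}\label{sec3}

We start with the resolvent estimate, from which the other two theorems are derived.

\subsubsection*{\textbf{Proof of Theorem \ref{res}}}
By duality we may assume $z=\lambda+i\varepsilon$ with $\varepsilon>0$. By \eqref{duh},
\[R_0(z)P_N=iS[g]P_N+i\sum_{M\ge1}T_{M,N},\]
where $|g|\le\mathbf 1_{[0,1]}$. Since $p<\rho$, we have $L^\rho\subset Y$ and $Y'\subset L^{\rho'}$. So \eqref{short} and Proposition \ref{far} give $\|R_0(z)P_N\|_{Y'\to Y}\le C$. Let $\widetilde P_N=P_{N/2}+P_N+P_{2N}$. Since $p,\rho\ge2$, the Littlewood--Paley inequality in $x$ and Minkowski's inequality yield
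\[\Big\|\sum_{N\ge1}R_0(z)P_NF\Big\|_Y^2\le C\sum_{N\ge1}\|R_0(z)P_NF\|_Y^2\le C\sum_{N\ge1}\|\widetilde P_NF\|_{Y'}^2\le C\|F\|_{Y'}^2 .\]

We may therefore suppose that $F=\sum_ke^{ikt}F_k(x)$ with each $\widehat F_k$ supported in $|\xi|\le1$. There are at most five terms with $|k-\lambda|\le2$. By \eqref{krs} each of them contributes at most $C\dist(z,\Z)^{-1/q}\|F\|_{Y'}$. For the other terms $|k+|\xi|^2-z|\ge|k-\lambda|/2$. We use Bernstein's inequality in $x$, the Hausdorff--Young inequality for $L^2(\R^n)$-valued functions of $t$, and H\"older's inequality with $1/p'=1/p+1/q$. Since $q>1$, the contribution of these terms is at most
\[C\Big(\sum_{|k-\lambda|>2}\frac{\|F_k\|_{L^2}^{p'}}{|k-\lambda|^{p'}}\Big)^{\frac1{p'}}
\le C\Big(\sum_k\|F_k\|_{L^2}^p\Big)^{\frac1p}\le C\|F\|_{L^{p'}_tL^2_x}\le C\|F\|_{Y'} .\]
This proves \eqref{resest}.\qed

\medskip

We record some consequences. For nonreal $z$,
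\begin{equation}\label{imag}
\im z\,\|R_0(z)F\|_2^2=\im\langle R_0(z)F,F\rangle .
\end{equation}
Hence $R_0(z)$ is also bounded from $Y'$ to $L^2$ and from $L^2$ to $Y$. By H\"older's inequality, multiplication by a function in $L^{2q}_tL^{2r}_x$ maps $Y$ to $L^2$ and $L^2$ to $Y'$.

\begin{lem}\label{cpt}
Let $A,B\in L^{2q}_tL^{2r}_x$. Then $AR_0(z)B$ is compact on $L^2$, and it extends norm continuously to each of the sets $\{\pm\im z\ge0\}\setminus\Z$.
\end{lem}

\begin{proof}
Finite sums $\sum_je^{ijt}a_j(x)$ with $a_j\in C_0^\infty(\R^n)$ are dense in $L^{2q}_tL^{2r}_x$. By \eqref{resest} we may thus take $A,B\in C_0^\infty(\R^n)$, independent of $t$. The operator is then the orthogonal sum of $A(-\Delta+k-z)^{-1}B$, $k\in\Z$. Each summand has the stated properties by the classical limiting absorption principle \cite{A}, and its norm is $O(|k-z|^{-1/q})$ by \eqref{krs}.
\end{proof}

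By this lemma and \eqref{resest}, for $\lambda\in\R\setminus\Z$ the limits $R_0(\lambda\pm i0):Y'\to Y$ exist in the weak operator sense and satisfy \eqref{resest}. Moreover, for such $\lambda$,
\begin{equation}\label{ls}
u\in L^2,\quad (K_0-\lambda)u=F\in Y'\quad\Longrightarrow\quad u=R_0(\lambda\pm i0)F .
\end{equation}
Indeed, $u=R_0(\lambda\pm i\varepsilon)(F\mp i\varepsilon u)$, and $\varepsilon R_0(\lambda\pm i\varepsilon)u\to0$ in $L^2$ because $K_0$ has no eigenvalues.

The next lemma shows that there are no resonances away from $\Z$. It takes the place of the weighted estimates in \cite{A,IS}. Its proof uses a decomposition into incoming and outgoing waves of the kind introduced by Enss \cite{E}.

\begin{lem}\label{decay}
Let $V$ be as in Theorem \ref{main} and let $I\subset\R\setminus\Z$ be compact. Suppose that $\lambda\in I$, $u\in Y$, and $u=-R_0(\lambda\pm i0)Vu$ for one choice of sign. Then for every $\ell$
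\[\|(1+|x|)^\ell u\|_2\le C(\ell,I,V)\|u\|_Y .\]
\end{lem}

\begin{proof}
Put $F=-Vu$ and $R_\pm=R_0(\lambda\pm i0)$. By \eqref{imag}, the form $\frac1{2i}\langle(R_+-R_-)\,\cdot\,,\cdot\,\rangle$ is positive semidefinite on $Y'$. It vanishes at $(F,F)$, since $\langle u,Vu\rangle$ is real. The Cauchy--Schwarz inequality then gives
\begin{equation}\label{both}
u=R_+F=R_-F .
\end{equation}

Choose a finite smooth partition of unity $1=\chi_0+\sum_{j\ge1}\chi_j$ on $\R^n$ as follows. The function $\chi_0$ is supported in $|\xi|^2\le\dist(I,\Z)/2$. For $j\ge1$, $\chi_j$ is a symbol of order zero which vanishes near the origin and is supported in $|\xi/|\xi|-e_j|\le1/4$ for some unit vector $e_j$. All $\chi_j(D)$ are bounded on $Y$. For $L\ge4$ put
\[F_L=\mathbf 1_{\{|x|\le L/4\}}F,\qquad E_j^\pm=\{|x|>L,\ \pm x\cdot e_j\le0\}.\]
We claim that for every $\ell$
\begin{equation}\label{err}
\|\mathbf 1_{\{|x|>L\}}\chi_0(D)R_+F_L\|_Y+\|\mathbf 1_{E_j^\pm}\chi_j(D)R_\pm F_L\|_Y\le C_\ell L^{-\ell}\|F\|_{Y'}.
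\end{equation}
It suffices to prove this with $R_0(\lambda\pm i\varepsilon)$ in place of $R_\pm$, uniformly in $0<\varepsilon\le1$. The two signs are symmetric, so let $z=\lambda+i\varepsilon$.

Summing the geometric series in \eqref{ker}, we see that for $0<t<2\pi$ the kernel of $\chi_0(D)R_0(z)$ has the spatial Fourier transform
\[\frac{i\chi_0(\xi)e^{it(z-|\xi|^2)}}{1-e^{2\pi i(z-|\xi|^2)}} .\]
These functions form a bounded set in $C_0^\infty$, so the kernel decays rapidly in space, uniformly in $t$. This gives the bound for the first term in \eqref{err}.

For the second term, let $x\in E_j^+$, $|y|\le L/4$ and $w=x-y$. Then $|w|\ge3L/4$ and $w\cdot e_j\le|w|/2$. Hence $w\cdot\xi\le\frac34|w||\xi|$ on the support of $\chi_j$, and $|w-2\sigma\xi|\ge c(|w|+\sigma|\xi|)$ for $\sigma>0$. Decompose $\chi_j$ into pieces with $|\xi|\sim2^m$, where $m$ is bounded below in terms of $I$. By integration by parts, each piece contributes at most $C_\ell2^{m(n-\ell)}(|w|+\sigma)^{-\ell}$ to $G_{\chi_j}(\sigma,w)$. We sum over $m$ and over positive $\sigma\in t+2\pi\Z$. It follows that the kernel of $\chi_j(D)R_0(z)$ at $(t,w)$ is $O(|w|^{1-\ell})$ for every $\ell>n$. Young's inequality completes the proof of \eqref{err}.

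Let $h(L)=\|\mathbf 1_{\{|x|>L\}}u\|_Y$. By \eqref{both}, we may represent $\chi_j(D)u$ on $E_j^\pm$ as $\chi_j(D)R_\pm F$. We apply \eqref{err} to $F_L$ and \eqref{resest} to $F-F_L$. This gives
\[h(L)\le C\|\mathbf 1_{\{|x|>L/4\}}V\|_{L^q_tL^r_x}\,h(L/4)+C_\ell L^{-\ell}\|u\|_Y .\]
Since $q<\infty$, the coefficient of $h(L/4)$ tends to zero as $L\to\infty$. So for $L\ge L_0(\ell,I,V)$,
\[L^\ell h(L)\le\tfrac12(L/4)^\ell h(L/4)+C_\ell\|u\|_Y .\]
Iterating, we get $h(L)\le CL^{-\ell}\|u\|_Y$ for every $\ell$. Since $p,\rho\ge2$, the lemma follows from H\"older's inequality on dyadic annuli.
\end{proof}

\subsubsection*{\textbf{Proof of Theorem \ref{main}}}
We recall from \cite{Y2,DPV} that under \eqref{class} there is a unique strongly continuous unitary propagator which satisfies Duhamel's formula and
\begin{equation}\label{loc}
\|U(\cdot,s)f\|_{L^p([t_0,t_0+2\pi];L^\rho)}\le C\|f\|_{L^2},\qquad s,t_0\in\R .
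\end{equation}
Following \cite{H,Y1}, we define a self-adjoint operator $K$ on $L^2(\T\times\R^n)$ by
\[e^{-i\sigma K}F(t)=U(t,t-\sigma)F(t-\sigma),\]
and we write $R(z)=(K-z)^{-1}$. Let $A=|V|^{1/2}$, $B=(\operatorname{sgn}V)A$ and $T(z)=AR_0(z)B$.

\smallskip
\noindent\textit{The domain of $K$.}
For $\im z>0$ we have $R(z)F(t)=i\int_{-\infty}^te^{i(t-s)z}U(t,s)F(s)\,ds$, and there is a similar formula for $\im z<0$. By \eqref{loc} and Minkowski's inequality, $R(z)$ is bounded from $L^2$ to $Y$. Duhamel's formula gives
\begin{equation}\label{id}
R(z)=R_0(z)-R_0(z)VR(z).
\end{equation}
Therefore $D(K)\subset Y$, $Ku=(K_0+V)u$ in the sense of distributions, and
\begin{equation}\label{form}
\langle Ku,v\rangle-\langle u,K_0v\rangle=\langle Au,Bv\rangle,\qquad u\in D(K),\ v\in D(K_0).
\end{equation}

Let $z$ be nonreal, and let $w\in Y$ satisfy $w=-R_0(z)Vw$. Since $\langle w,Vw\rangle$ is real, \eqref{imag} gives $w=0$. This has two consequences. First, $1+T(z)$ is injective, as we see by taking $w=-R_0(z)B\varphi$ for $\varphi$ in its kernel. Hence it is invertible by Lemma \ref{cpt}. Second, if $u\in L^2\cap Y$ and $(K_0+V)u\in L^2$, then $u\in D(K)$. For this we take $w=u-R(z)(K_0+V-z)u$.

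\smallskip
\noindent\textit{The eigenvalues of $K$.}
By \eqref{ls} and Lemma \ref{decay}, an eigenfunction with eigenvalue outside $\Z$ satisfies $(1+|x|)^\ell u\in L^2$ for all $\ell$. Suppose that there is an orthonormal sequence with $Ku_j=\lambda_ju_j$ and $\lambda_j\to\lambda\in\R\setminus\Z$. Then $Au_j=(\lambda_j-i)AR(i)u_j$ tends to zero weakly. By \eqref{ls} we have $Au_j=-T(\lambda_j+i0)Au_j$, so Lemma \ref{cpt} shows that the convergence is strong. But Lemma \ref{decay} and \eqref{resest} give
\[1=\|u_j\|_2\le C\|u_j\|_Y\le C\|Vu_j\|_{Y'}\le C\|Au_j\|_2,\]
which is a contradiction. Thus the eigenvalues outside $\Z$ have finite multiplicity and can accumulate only at points of $\Z$. In particular, the union $\mathcal E$ of $\Z$ and the set of eigenvalues is closed and countable.

\smallskip
\noindent\textit{The wave operators for $K$.}
Let $\lambda\in\R\setminus\mathcal E$ and suppose $(1+T(\lambda\pm i0))\varphi=0$. Then $u=-R_0(\lambda\pm i0)B\varphi$ satisfies $Au=\varphi$ and $u=-R_0(\lambda\pm i0)Vu$. By Lemma \ref{decay}, $u\in L^2\cap Y$. Also $(K_0+V)u=\lambda u$, so $u\in D(K)$ and $Ku=\lambda u$. Hence $u=0$ and $\varphi=0$.

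Let $I$ be a bounded open interval whose closure is disjoint from $\mathcal E$. By the Fredholm alternative and Lemma \ref{cpt}, $(1+T(z))^{-1}$ is uniformly bounded for $z=\lambda+i\varepsilon$, $\lambda\in I$, $0<|\varepsilon|\le1$. From \eqref{id} we have $AR(z)=(1+T(z))^{-1}AR_0(z)$. From \eqref{imag} we have $|\varepsilon|\|AR_0(z)\|_{2\to2}^2\le\|AR_0(z)A\|_{2\to2}$. Since $|B|=A$, Theorem \ref{res} gives
\begin{equation}\label{smooth}
\sup_{\lambda\in I,\ 0<|\varepsilon|\le1}|\varepsilon|\big(\|AR(\lambda+i\varepsilon)\|_{2\to2}^2+\|BR_0(\lambda+i\varepsilon)\|_{2\to2}^2\big)<\infty .
\end{equation}

We now apply the Kato--Lavine theorem \cite[Theorems XIII.30, XIII.31]{RS}. It states that if $A$ and $B$ are closed, $D(A)\supset D(K)$, $D(B)\supset D(K_0)$, and \eqref{form} and \eqref{smooth} hold, then
\[W_\pm=\operatorname*{s-lim}_{\sigma\to\pm\infty}e^{i\sigma K}e^{-i\sigma K_0}\]
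exist on $\Ran\mathbf 1_I(K_0)$ and map this space unitarily onto $\Ran\mathbf 1_I(K)$. The intervals $I$ exhaust $\R\setminus\mathcal E$, and $\mathcal E$ is countable. Hence $W_\pm$ exist on all of $L^2$, and their range is the orthogonal complement of the eigenvectors of $K$.

\smallskip
\noindent\textit{The wave operators for $U$.}
Put $\mathcal U_0=e^{2\pi i\Delta}$. Define unitary operators on $L^2(0,2\pi)\otimes L^2(\R^n)$ by $\mathcal JF(t)=U(t,0)F(t)$ and $\mathcal J_0F(t)=e^{it\Delta}F(t)$. By periodicity,
\[\mathcal J^{-1}e^{-2\pi iK}\mathcal J=1\otimes\mathcal U,\qquad \mathcal J_0^{-1}e^{-2\pi iK_0}\mathcal J_0=1\otimes\mathcal U_0 .\]
Taking $\sigma=2\pi m$, $m\in\Z$, we see that the strong limits $\Omega_\pm$ of $\mathcal U^{-m}\mathcal U_0^m$ exist and that $\mathcal J^{-1}W_\pm\mathcal J_0=1\otimes\Omega_\pm$. The operators $K$ and $e^{-2\pi iK}$ have the same pure point subspace, and that of $1\otimes\mathcal U$ is $L^2(0,2\pi)\otimes\Hp$. Therefore $\Ran\Omega_\pm=\Hp^\perp$.

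For $s=2\pi m$ and $s\le t\le s+2\pi$, Duhamel's formula and \eqref{loc} give
\[\|U(0,t)e^{it\Delta}f-U(0,s)e^{is\Delta}f\|_{L^2}\le C\|e^{i\sigma\Delta}f\|_{L^p_\sigma([s,s+2\pi];L^\rho)}.\]
The right side tends to zero as $|m|\to\infty$, by the global Strichartz estimate for $e^{i\sigma\Delta}$. This proves \eqref{ac}.

Finally, if $\mathcal Uf=e^{-2\pi i\lambda}f$, then $u(t)=e^{i\lambda t}U(t,0)f$ is periodic and $Ku=\lambda u$. Orthogonal vectors $f$ give orthogonal functions $u$. So the assertions on the eigenvalues and eigenvectors of $\mathcal U$ follow from those proved for $K$.\qed

\subsubsection*{\textbf{Proof of Theorem \ref{eig}}}
Write $\|V\|$ for the norm in $L^q_tL^r_x$. We may assume $z\notin\Z$. Then $u=-R_0(z)Vu$, where for real $z$ we use \eqref{ls}. By \eqref{resest},
\[1\le C_0\big(1+\dist(z,\Z)^{-1/q}\big)\|V\| .\]
This proves the theorem when $C_0\|V\|\le1/2$.

In the remaining case it suffices to show $|\im z|\le C(1+\|V\|^q)$, because $\dist(z,\Z)\le\frac12+|\im z|$. The function $v=e^{-izt}u$ solves $iv_t+\Delta v=Vv$. By the Strichartz estimates it is continuous with values in $L^2(\R^n)$. They also give $\|v(t)\|_{L^2}\le C\|v(s)\|_{L^2}$ whenever $s,t$ lie in an interval on which the $L^q_tL^r_x$ norm of $V$ is less than a small constant. We can cover $[0,2\pi]$ by $O(1+\|V\|^q)$ such intervals. In particular $v(0)\ne0$. Since $\|v(2\pi)\|_{L^2}=e^{2\pi\im z}\|v(0)\|_{L^2}$, the required bound follows.\qed

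\section{Necessary condition}\label{sec4}

We construct a solution which escapes along the $x_1$-axis inside a region of width $x_1^\nu$, $\nu<1/2$. The mechanism is that of Yafaev \cite{Ya}.

\subsubsection*{Proof of Proposition \ref{counter}}
Write $x=(x_1,x')\in\R\times\R^{n-1}$. Since $2r-n+1>2$, we can choose $0<\nu<1/2$ with $\nu(2r-n+1)>1$. On $\R^{n-1}$ let
\[\psi(y)=(1+|y|^2)^{-n},\qquad W=\Delta\psi/\psi,\]
so that $|W(y)|\le C(1+|y|)^{-2}$. Take a real smooth function $\zeta$ which vanishes on $(-\infty,1]$ and equals $1$ on $[2,\infty)$, and set
\[V(x)=\zeta(x_1)x_1^{-2\nu}W(x'/x_1^\nu),\qquad H=-\Delta+V .\]
Then $V$ is smooth and bounded, and $\int|V|^r\,dx\le C\int_1^\infty x_1^{-\nu(2r-n+1)}dx_1<\infty$.

Fix $0\ne g\in C_0^\infty(1,2)$. For $t\ge2$ define $w=e^{i\Phi}b$, where
\[\Phi=\frac{x_1^2+\nu|x'|^2}{4t},\qquad b=t^{-\frac12}g(x_1/t)\,x_1^{-\frac{\nu(n-1)}2}\psi(x'/x_1^\nu).\]
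The norm $\|w(t)\|_{L^2}$ is a positive constant, and
\begin{equation}\label{size}
\|w(t)\|_{L^\infty}\to0\quad(t\to\infty),\qquad \|w(t)\|_{L^1}\le Ct^{\frac{1+\nu(n-1)}2}.
\end{equation}
The vector field $\partial_t+2\nabla\Phi\cdot\nabla$ annihilates $x_1/t$ and $x'/x_1^\nu$. It follows that $b_t+2\nabla\Phi\cdot\nabla b+(\Delta\Phi)b=0$. Also $\Delta_{x'}b=Vb$ and $\Phi_t+|\nabla\Phi|^2=\nu(\nu-1)|x'|^2/(4t^2)$. Hence
\[(i\partial_t-H)w=e^{i\Phi}\Big(\frac{\nu(1-\nu)|x'|^2}{4t^2}\,b+\partial_{x_1}^2b\Big).\]
The $L^2(\R^n)$ norm of the right side is $O(t^{2\nu-2})$, which is integrable at infinity. So the limit $f=\lim_{t\to\infty}e^{itH}w(t)$ exists in $L^2(\R^n)$ and is not zero.

By \eqref{size}, $w(t)$ tends to zero weakly, and so does $e^{-itH}f$. Thus $f\in\Hp^\perp$. On the other hand, for $h\in L^1\cap L^2$ the dispersive estimate and \eqref{size} give
\[|\langle w(t),e^{it\Delta}h\rangle|\le Ct^{-\frac{(1-\nu)(n-1)}2}\|h\|_{L^1}.\]
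By density, $\langle f,e^{itH}e^{it\Delta}h\rangle\to0$ as $t\to\infty$ for every $h\in L^2$. If \eqref{ac} held, we could write $f=\Omega_+h$, and this limit would be $\|f\|_{L^2}^2\ne0$. Therefore \eqref{ac} fails.\qed

\end{document}
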